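# Conformal welding in every bordered topology: SLE and Polyakov's measure on moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weld quantum disks, or more general Liouville quantum gravity surfaces, into a bordered surface of arbitrary genus with any number of boundary components. For every $\gamma\in(0,2)$ we find the exact law of the result. The interfaces are the restriction SLEs of Zhan and Lawler, the field is a Liouville field, and the conformal moduli follow Polyakov's string measure, including its ghost factor. Beyond simply connected surfaces, such moduli laws were known only for annuli. We also prove that chordal SLE$_\kappa$ has finite partition function on every bordered Riemann surface for all $\kappa\le4$, which Lawler conjectured for planar domains.

## 1. Introduction

Zhan [Z] proved that reversible annulus SLE satisfies a restriction rule, and used it to construct multiple SLE in an annulus. Lawler [La] took this rule as the definition of SLE in general domains. Two questions arise. Is the resulting measure finite? And is its mass the matter partition function in Polyakov's theory of random surfaces [Po]? That theory predicts that the conformal structure of a random surface has density

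$$\text{ghost}\times\text{matter}\times\text{Liouville}.$$

See [DRV, GRV] for mathematical formulations.

**Previous results.** Lawler proved finiteness for $\kappa\le8/3$ and for annuli, and conjectured it for all $\kappa\le4$. For planar domains, Aru and Bordereau [AB] proved it when $\kappa=4$, and when $\kappa\in(8/3,4)$ and both endpoints lie on the same boundary component. Dubédat [Du] constructed the measures on Riemann surfaces and, given finiteness, obtained smoothness and the null-vector equation.

Conformal welding of quantum surfaces began with Sheffield [Sh]. When quantum disks are welded into a disk, the law was found in [AHS1, SY]. Ang, Remy and Sun [ARS] computed the modulus law of several random annuli from exact Liouville formulas; see also [DHTY]. For spheres with more holes, [SWX] computes area and length laws. To my knowledge, no moduli law was known for a surface of negative Euler characteristic.

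### Setting

Put $\gamma=\sqrt\kappa$ and

$$Q=\tfrac2\gamma+\tfrac\gamma2,\quad b=\tfrac{6-\kappa}{2\kappa},\quad c=b(3\kappa-8),\quad \beta=\gamma-\tfrac2\gamma,\quad\alpha_0=-\tfrac2\gamma .$$

With $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$ we have

$$\Delta_\gamma=1,\qquad\Delta_\beta=1-b,\qquad\Delta_{\alpha_0}=-1-b.\tag{1}$$

An object has *weight* $\Delta$ at a boundary point if replacing the coordinate $x$ there by $u$ multiplies it by $(dx/du)^\Delta$.

Let $S$ be a compact connected oriented surface with nonempty boundary, whose fundamental group is free of rank $n$. Let $A$ be a system of $N$ disjoint simple arcs joining boundary points. We allow finitely many further boundary points, called *typical*. Endpoints and typical points are the *marked points*. Fix a lift of each arc and each typical point to the universal cover.

Let $G=\mathrm{PSL}_2(\mathbb R)$. A complex structure on $S$, together with a uniformization of the universal cover by $\mathbb H$, gives a point $\xi=(\rho,(x_i))$. Here $\rho=(h_1,\dots,h_n)\in G^n$ generates a Schottky group $\Gamma$, and the $x_i$ are the lifted marked points. These points $\xi$ form a connected open set $\mathcal X$, and $\mathcal X/G$ is Teichmüller space. Let $\Omega$ be the domain of discontinuity of $\Gamma$, and let $\Sigma=(\overline{\mathbb H}\cap\Omega)/\Gamma$.

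Three objects are attached to $\xi$.

* The Selberg zeta function $Z(s)=\prod_{[h]}\prod_{m\ge0}(1-k_h^{s+m})$. The product is over primitive conjugacy classes, and $k_h<1$ is the multiplier.
* The restriction SLE measure $\mu_\xi$ on arc systems isotopic to $A$ (§3). It has total mass $\Psi(\xi)$ and weight $b$ at each endpoint.
* The Liouville field $\mathrm{LF}_\xi$ on $\Sigma$, with charge $\beta$ at endpoints and $\gamma$ at typical points (§4).

With $d\rho$ denoting Haar measure, define

$$\boxed{\ \widehat M_{S,A}=Z(2)\,Z(1)^{-c/2}\,d\rho\prod_i dx_i\ \mu_\xi(d\eta)\,\mathrm{LF}_\xi(d\phi)\ }\tag{2}$$

This is Polyakov's measure in Schottky coordinates. The factor $Z(2)\,d\rho$ is the ghost measure of the open bosonic string [DFLS; PS, (5.1)].

By (1), the measure (2) is $G$-invariant. Its quotient $M_{S,A}$ by Haar measure is a $\sigma$-finite measure on marked, curve-decorated quantum surfaces. Conversely, a hat denotes *uniform embedding*: the uniformization is chosen according to Haar measure.

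To define welding, cut $S$ along $A$ into pieces $S_p$. Each side of an arc is a boundary interval of a piece; declare its initial point typical.

1. Sample the pieces from $\prod_pM_{S_p,\emptyset}$, and lengths $(\ell_e)_{e\in A}$ from Lebesgue measure on $(0,\infty)^A$.
2. From each of the two initial points belonging to $e$, lay off an interval of quantum length $\ell_e$. Restrict to the event that no interval reaches the next marked point.
3. Conformally weld the paired intervals by quantum length.

Call the resulting measure $W_{S,A}$.

### Results

**Theorem 1.** *Let $\kappa\in(0,4]$.*

*(a) The function $\Psi$ is positive and smooth. If the lift of the arc $e$ joins $x_e$ to $y_e$, then*

$$\Psi(\xi)\le Z(1)^{N\min(c,0)/2}\prod_{e\in A}|x_e-y_e|^{-2b}.$$

*(b) On any compact bordered Riemann surface, the sum of $\Psi$ over all isotopy classes of arc systems with given endpoints is finite. In particular, Lawler's conjecture holds for SLE between any two boundary points of any finitely connected domain.*

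**Theorem 2.** *Let $\kappa\in(0,4)$, let $A\neq\emptyset$, and suppose $S$ is not a disk. The welding exists and is unique almost everywhere, and*

$$W_{S,A}=\mathrm{const}\cdot M_{S,A}.$$

*The constant lies in $(0,\infty)$ and depends only on $\kappa$ and the topological type.*

When the pieces are disks, this gives the joint law of moduli, interfaces and field for a surface glued from standard quantum disks. In general it says that Polyakov's measures are closed under welding. We make no claim about closed surfaces or about convergence of random maps.

As a check, take a flat annulus of circumference $1$ and height $\tau$, and let $\eta_D$ be Dedekind's function. Relative to SLE and the flat Liouville field, the density in (2) reduces to

$$\eta_D(2i\tau)\big(\sqrt\tau\,\eta_D(2i\tau)\big)^{-c}d\tau .$$

At $c=0$ this is the density found for the Brownian annulus in [ARS].

**Method.** Resampling identifies the welded surface up to an unknown measure on moduli. The quantum zipper makes that measure stationary for a diffusion on $\mathcal X$. The key computation, Lemma 2.2, finds the divergence of the Loewner flow by telescoping along the Cayley tree, and this produces $Z(2)$. The ratio of the unknown measure to Polyakov's then satisfies first-order equations that force it to be constant.

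## 2. The Loewner flow on Schottky space

Let $\mathcal X^\circ\subset\mathcal X$ be the set where $\infty$ lies in $\Omega$ and is not equivalent to a marked point. Write $x=x_1$ for an endpoint of an arc.

We use standard facts about Fuchsian Schottky groups [Bo]. The series $\sum_g|g'(x)|$ converges, and $|g'(x)|$ decays exponentially in the word length $|g|$. The product $Z(s)$ converges for $s\ge1$. These estimates are locally uniform, also under small complex perturbations, so the series below are analytic in their parameters. The limit set is homeomorphic to the space of ends of the Cayley tree.

Define

$$v_x(z)=\sum_{g\in\Gamma}\frac{g'(x)^2}{z-gx}=\frac1{z-x}+R(z,x),\qquad\theta=\sum_{g\ne1}\frac{g'(x)}{(x-gx)^2},$$

and put $r_0=R(x,x)$ and $r_1=\partial_1R(x,x)$. Note that $r_1\le0\le\theta$.

Let $K_{h,g}(z,\zeta)=g'(\zeta)^2/\big(h'(z)(hz-g\zeta)\big)$. Then

$$K_{h,h}(z,\zeta)=\frac1{z-\zeta}\Big(\frac{z-h^{-1}\infty}{\zeta-h^{-1}\infty}\Big)^3.\tag{3}$$

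So $q_h=K_{h,h}-K_{1,1}$ is a quadratic polynomial in $z$, that is, a vector field in $\mathfrak{sl}_2$. Moreover

$$h^*v_x-v_x=\sum_g g'(x)^2q_h(\cdot,gx).\tag{4}$$

Let $V=V_x$ be the vector field on $G^n$ that moves $h_j$ to $h_j\exp\big(t(h_j^*v_x-v_x)\big)$. On $\mathcal X^\circ$ put

$$\mathcal V=V+r_0\partial_x+\sum_{i\ge2}v_x(x_i)\partial_{x_i}.$$

A *deformation* is a smooth vector field $v$ on $\Omega$, symmetric under complex conjugation, with $h^*v-v\in\mathfrak{sl}_2(\mathbb R)$ for all $h\in\Gamma$. It is the velocity of an equivariant family of diffeomorphisms, so it moves $\xi$. Its Beltrami coefficient $\sigma=\bar\partial v$ is $\Gamma$-invariant. For functions transported by the family, a change of variables gives

$$\delta\int\nabla Y\cdot\nabla\tilde Y=-8\,\mathrm{Re}\int\sigma\,\partial Y\,\partial\tilde Y.\tag{5}$$

Let $\tau$ be a radial cutoff with small support, equal to $1$ near $x$. Subtract from $v_x$ all $\Gamma$-translates of the vector field $\tau(z)/(z-x)$. The result is a deformation that induces $\mathcal V$ and has $v'(x)=r_1$. Near $x$ it has $\sigma=-\bar\partial\tau/(z-x)$. If $T$ is holomorphic on $\operatorname{supp}\tau\setminus\{x\}$ and real on $\mathbb R$, Stokes' formula gives

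$$\frac2\pi\mathrm{Re}\int_\Sigma\sigma T=\text{the constant Laurent coefficient of }T\text{ at }x.\tag{6}$$

For $h\neq1$ with fixed points $p_\pm$, put $\omega_h=(p_+-p_-)/\big((x-p_+)(x-p_-)\big)$.

**Lemma 2.1.** *We have*

$$V\log Z(1)=\theta,\qquad V\log Z(2)=\sum_{h\ne1}\frac{k_h^2(2-k_h)}{(1-k_h)^2}\,\omega_h^2 .$$

*Proof.* Let $h$ be primitive and $L=-\log k_h$. The least Dirichlet energy on $\mathbb H/\langle h\rangle$ of a function with period $1$ is $\pi/L$. It is attained by $\log|z|/L$ in a coordinate where $h$ fixes $0$ and $\infty$. By (5) and (6), $VL=\sum_{\tilde h\in[h]}\omega_{\tilde h}^2$.

Differentiating $\log Z(s)=-\sum_{[h]}\sum_{m\ge1}k_h^{ms}/\big(m(1-k_h^m)\big)$ now gives

$$V\log Z(s)=\sum_{h\ne1}\frac{k_h^s\,(s-(s-1)k_h)}{(1-k_h)^2}\,\omega_h^2 .$$

Finally, $k_h\omega_h^2/(1-k_h)^2=h'(x)/(x-hx)^2$. ∎

**Lemma 2.2 (ghost identity).** *With respect to $dP=Z(2)\,d\rho\prod dx_i$,*

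$$\operatorname{div}_P\mathcal V=-r_1+\sum_{i\ge2}v_x'(x_i).$$

*Proof.* Consider a kernel $k(z,\zeta)$, regular on the diagonal, which is a vector field in $z$ and a quadratic differential in $\zeta$. Put $\mathcal Tk=(2\partial_z+\partial_\zeta)k|_{z=\zeta}$. This operation commutes with simultaneous Möbius pullback.

If $k=\sum_a\epsilon_a(z)k_a(\zeta)$ for a basis $(\epsilon_a)$ of $\mathfrak{sl}_2$, then $\mathcal Tk=\sum_a(\epsilon_ak_a'+2\epsilon_a'k_a)$. This is the trace of the map sending $\epsilon\in\mathfrak{sl}_2$ to the Lie derivative of $k$ along $\epsilon$ in the second variable.

Left-invariant vector fields preserve Haar measure. Hence $\operatorname{div}_{d\rho}V$ is the sum over $j$ of the trace, in $\epsilon$, of the derivative of (4) with $h=h_j$ under $h_j\to h_je^{t\epsilon}$. The dependence of $q_{h_j}$ on $p=h_j^{-1}\infty$ contributes $-\partial_pq_{h_j}(z,\zeta)|_{z=p}$, which vanishes by (3).

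The other terms come from occurrences of $h_j^{\pm1}$ in the reduced word $g$. Each occurrence gives a reduced factorization $g=uw$ that varies as $ue^{\pm t\epsilon}w$. The sign is $+$ if $u$ ends with $h_j$, and $-$ if $w$ begins with $h_j^{-1}$. Its contribution is

$$\pm\,\mathcal T\big(K_{h_jw,\,h_jg}-K_{w,g}\big)(x).\tag{7}$$

Since $uw$ is reduced and distinct ends give distinct limit points, $wx$ stays uniformly away from the pole $u^{-1}\infty$. Thus $u'$ and $u''/u'$ are bounded at $wx$, and (7) is $O(g'(x)^2)$. As $\sum_g|g|\,g'(x)^2<\infty$, we may regroup the terms by $h=w^{-1}g$. Those with $h=1$ vanish, because (3) gives $\mathcal Tq_{h_j}=0$.

Fix $h\ne1$. The coefficient of $\mathcal T(K_{h_jw,h_jwh}-K_{w,wh})$ is

$$\mathbf 1\{whw^{-1}\text{ ends with }h_j\}-\mathbf 1\{w\text{ begins with }h_j^{-1}\}.$$

Consider the Cayley tree with directed edges $w\to h_jw$. The second indicator says that this edge points towards $1$. The first says that it points towards $wh^m$ for all $m\geq1$, hence towards the end $\lim_m h^m$.

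The coefficients therefore form the unit flow along the ray from $1$ to that end. The sum telescopes to

$$\lim_w\mathcal TK_{w,wh}(x)-\mathcal TK_{1,h}(x).$$

Along the ray, $w^{-1}\infty$ tends to the repelling fixed point of $h$. In a coordinate where $hz=k_hz$, formula (3) shows that $K_{w,wh}\to k_h^2/(z-k_h\zeta)$. So the limit above is $k_h^2(k_h-2)(1-k_h)^{-2}\omega_h^2$. By Lemma 2.1,

$$\operatorname{div}_{d\rho}V=-V\log Z(2)-(2\partial_1+\partial_2)R(x,x).$$

Adding $V\log Z(2)$, $\partial_xr_0=(\partial_1+\partial_2)R(x,x)$ and $\sum_{i\ge2}v_x'(x_i)$ proves the lemma. ∎

**Lemma 2.3.** *The fields $\partial_x$, $\mathcal V$ and their brackets span every tangent space of $\mathcal X^\circ$.*

*Proof.* Suppose a covector kills $\partial_x$ and all $(\operatorname{ad}\partial_x)^k\mathcal V$. Write its components as $\lambda$ in $\rho$ and $\lambda_i$ in $x_i$. By analytic continuation,

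$$\lambda(V_\zeta)+\sum_{i\ge2}\lambda_iv_\zeta(x_i)=0$$

as a meromorphic function of $\zeta$ in the connected set $\Omega$. The pole at $\zeta=x_i$ forces $\lambda_i=0$.

Every tangent vector to $G^n$ is induced by a deformation $v$ vanishing near $\infty$. By the Ahlfors–Bers variation formula, $v$ is the Cauchy transform of $\sigma$. Unfolding gives $v=\pi^{-1}\int_{\Omega/\Gamma}\sigma(\zeta)v_\zeta\,d^2\zeta$. Hence $\lambda=0$. ∎

## 3. SLE on bordered surfaces

Let $m_\Sigma(K,L)$ be the mass of Brownian loops in $\Sigma$ meeting both $K$ and $L$, normalized as in [LW]. Let $\mu_{\mathbb H}(x,y)$ be $|x-y|^{-2b}$ times the chordal SLE$_\kappa$ law, and transport it to simply connected domains with weight $b$. For $D'\subset D$ agreeing near the endpoints, [LSW, LW] give

$$d\mu_{D'}/d\mu_D=\mathbf 1_{\eta\subset D'}\exp\big(\tfrac c2m_D(\eta,D\setminus D')\big).\tag{8}$$

A *corridor* is a union $D$ of disjoint simply connected neighbourhoods $D_e$ of the arcs of a system isotopic to $A$. Following [La, Du], define

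$$\mu_\xi=\exp\big(-\tfrac c2m_\Sigma(\eta,\Sigma\setminus D)\big)\prod_e\mu_{D_e}\quad\text{on }\{\eta_e\subset D_e\text{ for all }e\}.\tag{9}$$

Additivity of the loop measure shows that this definition is consistent and that (8) extends to subsurfaces. It also gives, for a system $A\cup B$,

$$\mu_\Sigma(d\eta_A\,d\eta_B)=\mu_\Sigma(d\eta_A)\,\mu_{\Sigma\setminus\eta_A}(d\eta_B).\tag{10}$$

### Loewner evolution

Let $\eta_t$ be a growing simple curve from $x$ in $\mathbb H$ whose $\Gamma$-translates are disjoint. Let $g_t$ and $W_t$ be its chordal Loewner maps and driving function. Let $f_t:\mathbb H\setminus\Gamma\eta_t\to\mathbb H$ be conformal with $f_t(z)=z+O(1/z)$.

The map $f_t$ determines a state $\xi_t$ whose first marked point is the image of the tip. Put $\Phi_t=f_t\circ g_t^{-1}$ and $a=\Phi_t'(W_t)$. In the time $ds=a^2dt$,

$$\partial_sf_s=2v_{x}\circ f_s,\tag{11}$$

where $v_x$ is evaluated at the current state.

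To see this, write $f_t\circ f_{t+\varepsilon}^{-1}(z)=z-\int\nu(du)/(z-u)$. The density of $\nu$ is $1/\pi$ times the imaginary part of the boundary values. So $\nu$ lives on the translates of a small interval $I$ at the tip. Comparison with $g_t\circ g_{t+\varepsilon}^{-1}$ gives $\nu(I)\sim2a^2\varepsilon$. Equivariance gives $\nu(gI)\sim g'(x)^2\nu(I)$, uniformly in $g$. This proves (11). The same argument applies if $\eta$ is the image of a chordal chain under a conformal map $\Phi_0$, with $\Phi_t=f_t\circ\Phi_0\circ g_t^{-1}$.

Let $W$ be $\sqrt\kappa$ times a Brownian motion, and let $\mathsf S$ denote the Schwarzian derivative at $W_t$. The calculation in [LSW, §5], with the extra regular term $R$ from (11), gives

$$dx=a\,dW+(\tfrac\kappa2-3)\Phi''dt+2a^2r_0\,dt,$$

$$\frac{d(a^b)}{a^b}=b\frac{\Phi''}{a}\,dW+\big(\tfrac c6\mathsf S\Phi+2ba^2r_1\big)dt.$$

So $\mathcal N_t=a^b\exp\big(-\int_0^t(\frac c6\mathsf S\Phi+2ba^2r_1)\big)$ is a positive local martingale. Weighting by it turns the first equation into $dx=\sqrt\kappa\,dB_s+2r_0\,ds$.

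For a simply connected neighbourhood $D$ of $\eta_t$ that embeds in $\Sigma$, we have

$$J_t:=m_\Sigma(\eta_t,\Sigma\setminus D)-m_{\mathbb H}(\eta_t,\mathbb H\setminus D)=\int_0^t\big(\tfrac13\mathsf S\Phi+2a^2\theta\big)dt.\tag{12}$$

This follows from the bubble decomposition [LW], used as in [Z, §7.1]: loops are discovered at twice the rate of the bubble measure at the tip. Contractible bubbles leaving $D$ have mass $-\frac16$ times the Schwarzian of the uniformizing map, and the chain rule gives the first term. Noncontractible bubbles lift to excursions from $x$ to $gx$. They all leave $D$, and their total mass is $\theta$.

Consequently

$$a^be^{-cJ_t/2}=\mathcal N_t\exp\int(2br_1-c\theta)\,ds.\tag{13}$$

### Proof of Theorem 1

Positivity is clear from (9).

*The bound.* First take one arc, and place its other endpoint at $\infty$. Formulas (11)–(13) remain valid. By (8) and (9), $\mu_\xi$ is the chordal SLE law in $\mathbb H$, restricted to curves with simple projection and weighted by $e^{-cJ_\infty/2}$.

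On this event the curve lies in a corridor. So $a\to1$ along a sequence of times tending to infinity, by [LSW, Lemma 6.2] and domain monotonicity. We have $r_1\le0$. Also $Z(1)\le1$ at all times, so Lemma 2.1 gives $0\le2\int\theta\,ds\le-\log Z(1)$. By (13),

$$e^{-cJ_\infty/2}\le Z(1)^{\min(c,0)/2}\lim_t\mathcal N_t .$$

The limit has expectation at most $1$, which proves the bound for one arc.

For several arcs, use (10) one arc at a time. If $c\le0$, then $\mu_{\Sigma\setminus\eta}\le\mu_\Sigma$ by (8). If $c\ge0$, apply the one-arc bound in the relevant component of $\Sigma\setminus\eta$. Its universal cover is a subdomain of $\mathbb H$, and the boundary Poisson kernel is monotone in the domain. This argument bounds the total mass of all systems with the given lifted endpoints.

*Part (b).* Homotopy classes of arcs from $x$ to $y$ correspond to lifts from $x$ to $gy$. The factor of such a class in the bound is $\big(g'(y)/(x-gy)^2\big)^b$, which decays exponentially in $|g|$.

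Only polynomially many classes with $|g|\le L$ contain a simple arc, by the argument of Birman and Series [BS]. Cut $S$ into a polygon along $n$ arcs avoiding $x$ and $y$, and use the dual generators. After removing bigons, a simple arc crosses the cuts $|g|$ times. It is determined by the numbers of its disjoint segments joining each pair among the $2n$ sides and the two endpoints. This gives at most $(L+2)^{(2n+2)^2}$ classes, so the sum converges.

*Smoothness.* By (8), (9) and the Markov property of chordal SLE, the initial segment $\eta_t$ has density

$$a^be^{-cJ_t/2}\prod_{i\ge2}f_t'(x_i)^b\,\Psi(\xi_t)$$

under $\mu_\xi$, relative to the Brownian Loewner chain. Given that segment, the remaining curves have the normalized law $\mu_{\xi_t}$. Here we omit typical points, on which $\Psi$ does not depend. Define

$$\mathcal B=\tfrac\kappa2\partial_x^2+2\mathcal V+2b\Big(r_1+\sum_{i\ge2}v_x'(x_i)\Big),\qquad\widetilde\Psi=Z(1)^{-c/2}\Psi .$$

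By (13) and Lemma 2.1, $\widetilde\Psi$ satisfies the local Feynman–Kac mean value identity for $\mathcal B$. It is locally bounded, so pairing with a test function and letting the time tend to zero gives $\mathcal B\widetilde\Psi=0$ as a distribution.

By Lemma 2.3 and Hörmander's theorem [H], $\widetilde\Psi$ agrees almost everywhere with a smooth function. The adjoint generator is also hypoelliptic, so the occupation measure of the diffusion is absolutely continuous. Letting the time tend to zero in the mean value identity then gives agreement everywhere. ∎

We have also shown that, under $\mu_\xi/\Psi(\xi)$, the state $\xi_s$ is a diffusion with smooth generator

$$\mathcal AF=\widetilde\Psi^{-1}\mathcal B(\widetilde\Psi F).\tag{14}$$

It leaves every compact subset of $\mathcal X^\circ$ before the curve ends, because the tip approaches the target.

## 4. The Liouville field

A *field* is a distribution $\phi$ on $\Omega$, even under conjugation, with $\phi\circ g+Q\log|g'|=\phi$ for $g\in\Gamma$. The same rule is used for all changes of coordinate. In this section $y=\operatorname{Im}z$.

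For smooth even functions $\phi$ and $\chi$, with $\chi$ compactly supported, put $\psi=\phi+Q\log y$ and

$$\mathcal S(\chi,\phi)=\frac1{4\pi}\int_{\mathbb H}\Big(\chi|\nabla\phi|^2-2Q\,\psi\,\frac{\partial_y\chi}y\Big).$$

This is a bordered version of the Liouville action in Schottky coordinates; compare [ZT].

**Lemma 4.1.** *Let $v$ be a smooth symmetric vector field, holomorphic near $\operatorname{supp}d\chi$, and let $f_t$ be diffeomorphisms with velocity $v$. Transport by $\chi_t\circ f_t=\chi$ and $\phi_t\circ f_t=\phi-Q\log|\partial f_t|$. Then*

$$\delta\mathcal S=-\frac2\pi\mathrm{Re}\int\chi\sigma T_\phi-\frac Q{2\pi}\int(\psi-Q)\nabla\chi\cdot\nabla\lambda,$$

*where $T_\phi=(\partial\phi)^2-Q\partial^2\phi$ and $\lambda=\operatorname{Im}v/y-\operatorname{Re}\partial v$.*

*Proof.* Write $\partial v=a_1+ia_2$. Use (5), the identity $\Delta a_1=4\operatorname{Re}\partial^2\sigma$, and integration by parts. They show that the variation of $\int\chi|\nabla\phi|^2$ is

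$$-8\,\mathrm{Re}\int\chi\sigma T_\phi+2Q\int\phi\,\nabla\chi\cdot\nabla a_1 .$$

After pullback, $\psi$ varies by $Q\lambda$ and $\log y$ varies by $\lambda+a_1$. So the terms of $4\pi\,\delta\mathcal S$ containing $\nabla\chi$ add up to

$$-2Q\int\nabla\chi\cdot\big(\psi\nabla\lambda+Q\log y\,\nabla a_1+Q\lambda\nabla\log y\big).$$

Where $v$ is holomorphic, the Cauchy–Riemann equations give

$$\log y\,\nabla a_1+\lambda\nabla\log y+\nabla\lambda=(\partial_y,-\partial_{\operatorname{Re}z})\big(a_2(\log y-1)\big).$$

The function $a_2(\log y-1)$ vanishes on $\mathbb R$. Hence the right side integrates to zero against $\nabla\chi$, and the lemma follows. ∎

The function $\lambda$ is $-\frac12$ times the hyperbolic divergence of $v$. It vanishes on $\mathfrak{sl}_2(\mathbb R)$, so $\mathcal S(\chi,\phi)$ is Möbius invariant. By linearity in $\chi$, this also defines $\mathcal S$ when the support contains $\infty$.

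For a smooth field $\phi$, choose $\chi$ with $\sum_g\chi\circ g=1$ and put $\mathcal S(\phi)=\mathcal S(\chi,\phi)$. Invariance and linearity show that the choice of $\chi$ is irrelevant. Unfolding shows that $\nabla\chi$ integrates to zero against every $\Gamma$-invariant one-form. Thus the last term in Lemma 4.1 vanishes for deformations. For the same reason, if $f$ is $\Gamma$-invariant then

$$\mathcal S(\phi+f)=\mathcal S(\phi)+\frac1{4\pi}\int_\Sigma|\nabla f|^2-\frac1{2\pi}\int_\Sigma f\Delta\phi .$$

Let $Y_j$ be even harmonic functions on $\Omega$ with $Y_j\circ h_k-Y_j=\delta_{jk}$. Put

$$\mathcal G_{jk}=\int_\Sigma\nabla Y_j\cdot\nabla Y_k,\qquad Z_0=\big(\det\mathcal G/Z(1)\big)^{1/2}.$$

This is the free boson factor in [DFLS]. Let $X$ be the Neumann Gaussian free field on $\Sigma$, with covariance $\sim-\log|z-w|$ and any normalization of its additive constant. For a smooth field $\phi_0$, define

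$$\mathrm{LF}[F]=Z_0\,e^{-\mathcal S(\phi_0)}\int_{\mathbb R}\mathbb E\Big[F(\phi_0+X+t)\,e^{\frac1{2\pi}\int_\Sigma(X+t)\Delta\phi_0}\Big]dt .$$

By the Cameron–Martin theorem, this does not depend on $\phi_0$. For the disk it is the usual $\mathrm{LF}_{\mathbb H}$, up to a constant.

A *charge* $\alpha$ at a boundary point is inserted by weighting with $\varepsilon^{\alpha^2/4}e^{\alpha\phi_\varepsilon/2}$ and letting $\varepsilon\to0$. Here $\phi_\varepsilon$ is the semicircle average in a boundary coordinate. The insertion has weight $\Delta_\alpha$. We use three standard Gaussian facts; compare [AHS2, §2].

* **Markov property.** Given the field outside a small simply connected, relatively open set, the field inside is the sum of its harmonic extension, a Dirichlet–Neumann free field, and the Green potentials of the charges inside. This conditional law is independent of the coordinate and of the ambient surface. Here "small" means relatively compact in a chart.
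* **Change of charge.** Suppose an $\varepsilon$-half-disk contains no other charge. On the $\sigma$-algebra outside it, changing $\alpha$ to $\alpha'$ has density
$$\varepsilon^{(\alpha'^2-\alpha^2)/4}e^{(\alpha'-\alpha)\phi_\varepsilon/2}.\tag{15}$$
* **Typical points.** Sampling a point from quantum boundary length is the same as inserting a charge $\gamma$ at a point sampled from Lebesgue measure.

Suppose there are no typical points. Put charge $\alpha_0$ at $x$, charge $\beta$ at the other endpoints, and a charge $\alpha_\infty$ at $\infty$ in the coordinate $-1/z$. Choose $\alpha_\infty$ so that the total charge is $2Q(1-n)$. By Gauss–Bonnet, the resulting measure has the form

$$C(\xi)\times(\text{a probability law modulo constants})\times(\text{Lebesgue measure on constants}).$$

The function $C$ is positive and smooth on $\mathcal X^\circ$.

**Proposition 4.2.** *We have $\mathcal B^*C=0$, where the adjoint is taken with respect to $P$.*

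*Proof.* By Lemma 2.2 and (1),

$$\mathcal B^*=\tfrac\kappa2\partial_x^2-2\mathcal D,\qquad\mathcal D=\mathcal V+\Delta_{\alpha_0}r_1+\Delta_\beta\sum_{i\ge2}v_x'(x_i).$$

*A Ward identity.* Smear each charge $\alpha_i$ by a fixed smooth radial probability density $d_i$ on a tiny half-disk. Gaussian integration gives

$$\log(C/Z_0)=\mathrm{const}+\max_\phi\Big(-\mathcal S(\phi)+\sum_i\tfrac{\alpha_i}2(\phi,d_i)\Big).$$

The maximizer $u$ is harmonic off the half-disks. Just outside the $i$-th one it equals $-\alpha_i\log|z-x_i|$ plus a harmonic function.

Take a deformation that is holomorphic near the half-disks and near $\operatorname{supp}d\chi$. To differentiate the maximum, it suffices to transport $u$. The variation of $(u,d_i)$ is

$$-\big((v-v(x_i))\cdot\nabla u+Q\operatorname{Re}v',\,d_i\big)=(\tfrac{\alpha_i}2-Q)\,v'(x_i).$$

Indeed, the harmonic part of $u$ averages to zero. The radial part has $r\partial_ru$ equal to $-\alpha_i$ times the mass of $d_i$ within radius $r$, and that mass has average $\frac12$. Lemma 4.1 now gives

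$$\delta\log(C/Z_0)+\sum_i\Delta_{\alpha_i}v'(x_i)=\frac2\pi\mathrm{Re}\int_\Sigma\sigma T_u.\tag{16}$$

In the two applications below, $v$ vanishes to third order at $\infty$ as a vector field, so the charge there contributes nothing.

Expand $\partial u=-\frac{\alpha_0}{2(z-x)}+j_0+j_1(z-x)+\cdots$. The constant coefficient of $T_u$ is $j_0^2-(\alpha_0+Q)j_1$, and its residue is $-\alpha_0j_0$. By (6) and (16),

$$2\mathcal DC/C=2j_0^2-\gamma j_1+2V\log Z_0 .$$

Applying (16) to the sum of the translates of the vector field $\tau$ gives $\partial_x\log C=\alpha_0j_0$. Define $B_0$ by

$$\partial_x\partial u=-\tfrac{\alpha_0}2\big((z-x)^{-2}+B_0+O(z-x)\big).$$

Then $\partial_xj_0=j_1-\alpha_0B_0/2$, and therefore

$$\tfrac\kappa2\,\partial_x^2C/C=2j_0^2-\gamma j_1-B_0 .$$

It remains to show that $B_0=-2V\log Z_0$.

*The boson factor.* Put $\omega_j=2\partial Y_j(x)$. Each $Y_j$ minimizes energy for its periods, so (5) and (6) give $V\mathcal G_{jk}=-\pi\omega_j\omega_k$. Hence

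$$-2V\log Z_0=\theta+\pi\,\omega^T\mathcal G^{-1}\omega .$$

The function $E(z)=-\sum_gg'(x)/(z-gx)$ has invariant differential and real periods $p_j$. So $F=\operatorname{Re}E-\sum p_jY_j$ is $\Gamma$-invariant. Comparing singularities gives $\partial_xu=-\alpha_0F+\mathrm{const}$, and thus $B_0=\theta-\sum p_j\omega_j$.

Remove a half-disk at $x$ and let its radius tend to zero. Green's formula gives $\int\nabla F\cdot\nabla Y_k\to\frac\pi2\omega_k$. Since $\operatorname{Im}E$ is invariant and vanishes on the boundary, Stokes' formula gives

$$\int\nabla\operatorname{Re}E\cdot\nabla Y_k=\int dY_k\wedge d\operatorname{Im}E\to-\tfrac\pi2\omega_k .$$

Subtracting, we get $\mathcal Gp=-\pi\omega$. So $B_0=\theta+\pi\,\omega^T\mathcal G^{-1}\omega$, as required. ∎

## 5. The welded surface given its moduli

From now on $\kappa<4$. We use two known results.

**(W1) Quantum disks** ([AHS1, Theorem 2.2] and [AHS2, §2]; see also [SY]). For a disk with typical points and no arcs, $M$ is a constant multiple of the standard quantum disk measure. With one typical point, the perimeter has density $\mathrm{const}\cdot L^{-1-4/\kappa}$. The conclusion of Theorem 2 holds for a disk with one arc.

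**(W2) The quantum zipper** [Sh, Theorems 1.2–1.4]. Let $\phi$ be a Neumann free field on $\mathbb H$ plus $\frac2\gamma\log|z|$, modulo constants. Cutting along an independent SLE$_\kappa$ for a fixed capacity time, and recentring, preserves its law. The two sides of the cut have matching quantum lengths, and the new field determines the cut by conformal welding.

With a Lebesgue additive constant, the field in (W2) is $\mathrm{LF}_{\mathbb H}$ with charges $\alpha_0$ at $0$ and $2Q-\alpha_0$ at $\infty$. As usual, we identify a field with its restriction to the complement of the interfaces, which determines it almost everywhere.

**Lemma 5.1 (erasing arcs).** *Let $A\cup B$ be an arc system, and let $B_p$ be the part of $B$ in the piece $S_p$ of $S\setminus A$. Suppose the conclusion of Theorem 2 holds for each $(S_p,B_p)$ with $B_p\ne\emptyset$. Suppose also that*

$$\widehat W_{S,A\cup B}=\mathfrak n(d\xi)\,\mu_\xi\,\mathrm{LF}_\xi$$

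*with $\mathfrak n$ $\sigma$-finite. Write $\xi=(\xi',x_B)$, where $x_B$ lists the endpoints of $B$. Then $\mathfrak n=\mathfrak n'(d\xi')\,dx_B$ on $\mathcal X$, and*

$$\widehat W_{S,A}=\mathrm{const}\cdot\mathfrak n'(d\xi')\,\mu_{\xi'}\,\mathrm{LF}_{\xi'}.$$

*Proof.* Welding along $B$ first describes $W_{S,A\cup B}$, up to a constant, as the welding along $A$ of $\prod_pM_{S_p,B_p}$. Embed $\Sigma$ and the pieces uniformly. Let $u_i$ be the endpoints of $B$ in the coordinates of the pieces. Using those coordinates, perform three operations:

1. forget $\eta_B$;
2. divide by the SLE partition functions of the $(S_p,B_p)$, which are finite and positive by Theorem 1;
3. change the charges at the $u_i$ from $\beta$ to $0$.

For the last operation, weight by (15) on the event that the half-disks are disjoint and miss the glued intervals and the other marked points. This event is determined by the fields outside the half-disks. On it, so are the existence, uniqueness and geometry of the welding. Hence (15) applies in both descriptions of the measure, and we may let $\varepsilon\to0$.

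In the description by pieces, the result is $\widehat W_{S,A}\otimes\prod du_i$. In the description on $\Sigma$, by (10), it is

$$\prod_i(dx_i/du_i)^{-b-\Delta_\beta}\ \mathfrak n(d\xi)\,\mu_{\xi'}\,\mathrm{LF}_{\xi'} .$$

Since $b+\Delta_\beta=1$, we obtain $\widehat W_{S,A}\otimes dx_B=\mathrm{const}\cdot\mathfrak n(d\xi)\,\mu_{\xi'}\mathrm{LF}_{\xi'}$ on $\mathcal X$. Integrating against a probability density in $x_B$ on each fibre gives the formula for $\widehat W_{S,A}$. Substituting it back gives the formula for $\mathfrak n$. ∎

Call $A$ *filling* if all its pieces are disks. Call it *doubled* if it is obtained from a filling system by replacing each arc with two parallel copies.

The next proposition uses resampling. The argument for the curves is Zhan's [Z, §8.2], and field resampling is used in [ASY, ARS]. That the class of Liouville surfaces is closed under welding is announced in [An] as joint work with Yu.

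**Proposition 5.2.** *Let $n\geq1$, let $A$ be doubled, and suppose there are no typical points. Then the welding exists and is unique, and $\widehat W_{S,A}=\mathfrak n(d\xi)\,\mu_\xi\,\mathrm{LF}_\xi$ with $\mathfrak n$ locally finite on $\mathcal X^\circ$.*

*Proof.* Every arc $e$ separates two distinct pieces. Weld these first, and embed the resulting disk $\mathsf D_e$ uniformly in $\mathbb H$. By (W1), up to a constant we get

$$\mu_{\mathbb H}(w,w')(d\eta_e)\ \mathrm{LF}_{\mathbb H}^{(\beta,w),(\beta,w'),(\gamma,z_i)_i}(d\phi)\ dw\,dw'\prod_idz_i\tag{17}$$

times the laws of the other pieces and lengths, restricted to the event that the remaining intervals fit.

The disks $\mathsf D_e$, with those intervals removed, form an atlas of the welded surface. So the welding exists. It is unique because SLE$_\kappa$ is conformally removable, as in [Sh].

*The field.* Call $(\xi,\eta)$ the *geometry*. Let $O$ be a fixed region in the coordinate of (17). The event that $\overline O$ misses the glued intervals is determined by the field outside $O$. On that event the geometry does not depend on the field in $O$. Using countably many such $O$, we see that, given the geometry, the Markov property holds in every region compactly contained in a chart.

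As measurable functions of the geometry, choose two relatively open sets covering $\Sigma$. Let $O_1$ be a union of thin disjoint neighbourhoods of the arcs. Let $O_2$ be the complement of thinner closed neighbourhoods. Let $R_i$ resample the field in $O_i$. Both kernels are reversible for $\widehat W$, and for $\mathrm{LF}_\xi$ at each geometry.

The output of $R_2$ depends only on the field near $\Sigma\setminus O_2$, which is a compact subset of $O_1$. After $R_1$, the laws of that restriction for different initial fields are mutually absolutely continuous, by the Cameron–Martin theorem. So all the laws $R_1R_2(\phi,\cdot)$ are equivalent. By invariance, they are equivalent to $\mathrm{LF}_\xi$.

It follows that $\widehat W=\widehat WR_1R_2$ has a density with respect to $\mathfrak m_0\otimes\mathrm{LF}_\xi$, where $\mathfrak m_0$ is a probability measure equivalent to the law of the geometry. By reversibility, each $R_i$ leaves this density unchanged almost everywhere. So the density depends only on the geometry, and $\widehat W=\mathfrak m(d\xi\,d\eta)\,\mathrm{LF}_\xi$.

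*The curves.* By (17), under $\mathfrak m$ each arc is conditionally a chordal SLE in the complement of the others. Restrict $\mathfrak m$ to a corridor $D$ and weight it by $\exp(\frac c2m_\Sigma(\eta,\Sigma\setminus D))$. By (8), each $\eta_e$ is now conditionally a chordal SLE in $D_e$, whatever the other arcs are. The arcs are therefore independent given $\xi$. So $\mathfrak m=\mathfrak n_D(d\xi)\,\mu_\xi$ on $\{\eta\subset D\}$.

Fix countably many corridors in $S$ that cover all systems, and transport them measurably to each $\Sigma$. If two corridors contain a common system, their intersection has positive $\mu_\xi$-mass, so their measures $\mathfrak n_D$ agree. An isotopy links any two corridors by a finite chain of such pairs. Hence $\mathfrak m=\mathfrak n(d\xi)\,\mu_\xi$.

*Local finiteness.* Let $\ell'$ be the vector of lengths of the unglued boundary arcs. By (W1), the density of $(\ell,\ell')$ under $W$ is $\mathrm{const}\cdot\prod_pL_p^{-1-4/\kappa}$, where $L_p$ is the perimeter of $S_p$.

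Each arc borders exactly one of the quadrilaterals created by doubling. Since $1+4/\kappa>2$, the factor of each quadrilateral is integrable in its two glued lengths. Thus $W(\ell'\in[1/r,r]^{2N})<\infty$ for every $r$.

Now let $\xi$ range over a compact set $K\subset\mathcal X^\circ$. The Gaussian fields in $\mathrm{LF}_\xi$ have the same logarithmic singularities up to uniformly bounded smooth terms, and $\beta<Q$. So, with the additive constant in a bounded range, the logarithms of the boundary lengths are tight. For large $r$, the quantity $\Psi(\xi)\,\mathrm{LF}_\xi(\ell'\in[1/r,r]^{2N})$ is therefore bounded below on $K$ by a positive constant. Since $G$ acts properly on $\mathcal X$, we conclude that $\mathfrak n(K)<\infty$. ∎

## 6. The law of the moduli

Keep the setting of Proposition 5.2. Fix an arc $e$ with endpoint $x=x_1$, corresponding to $w$ in (17). Let $\mathcal Y\subset\mathcal X^\circ$ be the open set where $\infty$ lies on one of the two unglued boundary arcs adjacent to $x$. Every $G$-orbit meets $\mathcal Y$.

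An embedding is specified by the 2-jet $(u,u',u'')$ at $t=0$ of the boundary point with coordinate $-1/t$. In these terms Haar measure is $du\,du'\,du''/u'^3$. This measure is invariant under every smooth change of the boundary coordinate $u$.

Over $\mathcal Y$, we may therefore embed both $\mathsf D_e$ and $\Sigma$ uniformly using the same jet. The map $\Phi$ from the first embedding to the second is then $z+O(1/z)$. Put $a=\Phi'(w)$.

In (17), change the charge at $w$ to $\alpha_0$ and insert the charge $\alpha_\infty$ at $\infty$. Also restrict to $\ell_{e'}\in[1,e^{\gamma/2}]$, for one fixed arc $e'\neq e$. Call the resulting measure $\Theta$.

As in Lemma 5.1, the same changes of charge can be made on $\Sigma$. They produce the factor $a^{\Delta_{\alpha_0}-\Delta_\beta}=a^{-2}$. The restriction on $\ell_{e'}$ confines the additive constant to an interval of length $1$. So under $\mathcal P=a^2\Theta$, the geometry has law

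$$\mathfrak n(d\xi)\,C(\xi)\,\mu_\xi(d\eta)\quad\text{on }\mathcal Y.\tag{18}$$

Let $U_t$ unzip $\eta_e$ for capacity time $t$ in $\mathsf D_e$. It is defined until the curve ends. Its inverse zips by quantum length. The inverse is defined until the zipped interval reaches a glued interval, $w'$ or $\infty$.

**Lemma 6.1.** *The map $U_t$ carries $\Theta$ on its domain to $\Theta$ on its range.*

*Proof.* This is a Liouville form of (W2); compare [An]. Fix the final tip $W_t$ and sample the Brownian driving function backwards. Sample the initial field with charges $\alpha_0$ at $W_0$ and $2Q-\alpha_0$ at $\infty$. By (W2), the final field is the Liouville field with these charges at $W_t$ and $\infty$, and it determines the driving function.

Apply (15) in the final coordinate to put charges $\beta,\gamma,\alpha_\infty$ at prescribed final points $g_t(w'),g_t(z_i),\infty$, away from the unzipped interval. For the initial field, this puts the same charges at $w',z_i,\infty$, with the factor $g_t'(w')^{-\Delta_\beta}\prod_ig_t'(z_i)^{-1}$.

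Multiply by $|W_t-g_t(w')|^{-2b}$, and integrate all final positions against Lebesgue measure. After changing variables to the initial positions, the total factor is

$$g_t'(w')^b\,|W_t-g_t(w')|^{-2b}.$$

This is the density of $\mu_{\mathbb H}(w,w')$ up to time $t$ relative to Wiener measure.

Finally, attach the rest of the curve, the other pieces and the lengths. Unzipping preserves quantum length on the glued intervals, so the restrictions on the two sides correspond. ∎

By the lemma, the measure $\Theta(d\omega)\,dt$ is invariant under $(\omega,t)\mapsto(U_t\omega,-t)$. Multiply it by the symmetric factor $a(\omega)^2a(U_t\omega)^2$. This shows that the flow in the time $ds=a^2dt$ preserves $\mathcal P$ for almost every $s$. Below we use only values of $s$ whose dyadic multiples all have this property.

By (11) and (18), under $\mathcal P$ the state $\xi_s$ evolves forwards as the diffusion (14). Its initial law is the Radon measure $m=C\,\Psi\,\mathfrak n$.

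**Lemma 6.2.** *For every $F\in C_c^\infty(\mathcal Y)$ we have $\int\mathcal AF\,dm=0$.*

*Proof.* Let $K\subset\mathcal Y$ be a compact neighbourhood of $\operatorname{supp}F$. Let $E_s^+$ be the event that the flow is defined on $[0,s]$ and the state stays in $K$. Let $E_s^-$ be the same event for $[-s,0]$. Invariance and Dynkin's formula give

$$\mathcal P[F(\xi_0);E_s^-]=\mathcal P[F(\xi_s);E_s^+]=\int(F+s\,\mathcal AF)\,dm+o(s).$$

So it suffices to show that $\mathcal P[\xi_0\in\operatorname{supp}F,\ (E_s^-)^c]=o(s)$.

The backward flow cannot end in finite $s$-time while the state stays in $K$. Consider the two neighbours of $x$ among the lifted marked points and $\infty$. Their trajectories stay away from the poles of $v_x$. By (11), a neighbourhood of each is never zipped. The zipped interval thus stays in a compact part of the available arc. There the field is absolutely continuous with respect to the field in (W2), so zipping can continue.

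On the exceptional event, the backward path therefore moves a fixed distance within time $s$ before leaving $K$. Expand in binary the time at which it first does so. For some $k$, the path moves at least $\mathrm{const}\cdot2^{-k/8}$ over one of the $2^k$ dyadic intervals of length $s2^{-k}$, while staying in $K$.

By invariance, $m(K)<\infty$, and the fourth moment bound for a diffusion with bounded coefficients, the exceptional event has measure at most

$$\mathrm{const}\sum_k2^k\,(s2^{-k})^2\,2^{k/2}=O(s^2).\qquad∎$$

### Proof of Theorem 2

*Doubled systems.* Write $\mathfrak n=\mathfrak h\,Z(1)^{-c/2}P$, where $\mathfrak h$ is a nonnegative distribution on $\mathcal Y$. We must show that $\mathfrak h$ is constant.

Apply Lemma 5.1 with $B=\{e\}$; its hypothesis holds by (W1). This gives

$$\partial_x\mathfrak h=0 .$$

Next, $m=\mathfrak h\,C\,\widetilde\Psi\,P$. So Lemma 6.2 and (14) say that $\mathcal B^*(\mathfrak hC)=0$. By Proposition 4.2 and $\partial_x\mathfrak h=0$, the left side equals $-2C\,\mathcal V\mathfrak h$. Hence

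$$\mathcal V\mathfrak h=0 .$$

All brackets of $\partial_x$ and $\mathcal V$ now annihilate $\mathfrak h$. By Lemma 2.3, $\mathfrak h$ is locally constant on $\mathcal Y$.

Both $\widehat W$ and $\widehat M$ are $G$-invariant, $G\mathcal Y=\mathcal X$, and $\mathcal X$ is connected. Therefore $\widehat W=\mathrm{const}\cdot\widehat M$. The constant is finite because $\mathfrak n$ is locally finite, and positive because $W\ne0$.

*Filling systems.* Start from the doubled system, and erase one arc from each parallel pair in turn. Each erased arc separates two distinct disks, so Lemma 5.1 applies by (W1). Then add any typical points by sampling them from quantum length on both sides of the identity.

*General systems.* In each piece $S_p$ that is not a disk, choose a filling system $B_p$ with endpoints on $\partial S$. The theorem is now known for every $(S_p,B_p)$, and for the filling system $A\cup\bigcup_pB_p$. Lemma 5.1 erases the $B_p$ and gives $W_{S,A}=\mathrm{const}\cdot M_{S,A}$. ∎

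## References

[AB] J. Aru, P. Bordereau, *SLE and its partition function in multiply connected domains via the Gaussian free field and restriction measures*, arXiv:2405.20148.

[AHS1] M. Ang, N. Holden, X. Sun, *Conformal welding of quantum disks*, Electron. J. Probab. 28 (2023).

[AHS2] M. Ang, N. Holden, X. Sun, *Integrability of SLE via conformal welding of random surfaces*, Comm. Pure Appl. Math. 77 (2024).

[An] M. Ang, *Liouville conformal field theory and the quantum zipper*, arXiv:2301.13200.

[ARS] M. Ang, G. Remy, X. Sun, *The moduli of annuli in random conformal geometry*, arXiv:2203.12398.

[ASY] M. Ang, X. Sun, P. Yu, *Quantum triangles and imaginary geometry flow lines*, arXiv:2211.04580.

[Bo] D. Borthwick, *Spectral Theory of Infinite-Area Hyperbolic Surfaces*, 2nd ed., Birkhäuser, 2016.

[BS] J. Birman, C. Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).

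[DFLS] P. Di Vecchia, M. Frau, A. Lerda, S. Sciuto, *A simple expression for the multiloop amplitude in the bosonic string*, Phys. Lett. B 199 (1987).

[DHTY] X. Di, N. Holden, Z. Tu, P. Yu, *Oriented planar maps and annular mating of trees*, arXiv:2608.27630.

[DRV] F. David, R. Rhodes, V. Vargas, *Liouville quantum gravity on complex tori*, J. Math. Phys. 57 (2016).

[Du] J. Dubédat, *SLE and Virasoro representations: localization*, Comm. Math. Phys. 336 (2015).

[GRV] C. Guillarmou, R. Rhodes, V. Vargas, *Polyakov's formulation of 2d bosonic string theory*, Publ. Math. IHÉS 130 (2019).

[H] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).

[La] G. Lawler, *Defining SLE in multiply connected domains with the Brownian loop measure*, arXiv:1108.4364.

[LSW] G. Lawler, O. Schramm, W. Werner, *Conformal restriction: the chordal case*, J. Amer. Math. Soc. 16 (2003).

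[LW] G. Lawler, W. Werner, *The Brownian loop soup*, Probab. Theory Related Fields 128 (2004).

[Po] A. Polyakov, *Quantum geometry of bosonic strings*, Phys. Lett. B 103 (1981).

[PS] S. Playle, S. Sciuto, *Pinching parameters for open (super) strings*, arXiv:1709.10117.

[Sh] S. Sheffield, *Conformal weldings of random surfaces: SLE and the quantum gravity zipper*, Ann. Probab. 44 (2016).

[SWX] X. Sun, B. Wu, S. Xu, *String equation for conformal loop ensemble on Liouville quantum gravity sphere*, arXiv:2609.17826.

[SY] X. Sun, P. Yu, *SLE partition functions via conformal welding of random surfaces*, arXiv:2309.05177.

[Z] D. Zhan, *Restriction properties of annulus SLE*, arXiv:1109.2328.

[ZT] P. Zograf, L. Takhtajan, *On uniformization of Riemann surfaces and the Weil–Petersson metric on Teichmüller and Schottky spaces*, Math. USSR Sb. 60 (1988).
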